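# Badly approximable points on smooth manifolds and affine subspaces: winning up to a sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weighted badly approximable points are hyperplane absolute winning on every finitely differentiable nondegenerate manifold. The same holds on nondegenerate submanifolds of an affine subspace, under a Diophantine condition that reaches the critical exponent. The condition asks for a gain of every power of log log over the obvious necessary one. We show that no fixed power suffices, and that the first power does not even guarantee one badly approximable point. We also give a necessary and sufficient criterion valid for every affine subspace.

## 1. Results

Fix weights $w_1,\dots,w_n>0$ with sum $1$. For $v=(p,q)\in\mathbb R\times\mathbb R^n$ write
$$v(y)=p+q\cdot y,\qquad H(v)=\max_i|q_i|^{1/w_i}.$$
A *form* is an integer vector $v$ with $q\ne0$. The set $\mathbf{Bad}(w)$ consists of the $y\in\mathbb R^n$ with $\inf_{h\ge1}\max_i h^{w_i}\operatorname{dist}(hy_i,\mathbb Z)>0$, where $h$ runs over integers. By Mahler's transference principle (see [Be]), this is equivalent to
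$$\inf_{\text{forms }v}H(v)|v(y)|>0 .$$

Let $L\subset\mathbb R^n$ be an affine subspace of positive dimension. Fix a norm $|\cdot|_L$ on the affine functions on $L$, and write $|v|_L$ for the norm of the restriction of $v$. Then $L\cap\mathbf{Bad}(w)$ is empty unless
$$\inf_{\text{forms }v}H(v)|v|_L>0.\tag{D$_0$}$$

Let $U\subset\mathbb R^d$ be open and let $k\ge2$. A map $\phi:U\to L$ is *$k$-nondegenerate in $L$* if it is $C^k$ and, at every point, its partial derivatives of orders $1,\dots,k$ span the direction of $L$. It is *nondegenerate in $L$* if this holds near each point for some $k$. Every nonconstant analytic map on a connected domain is nondegenerate in the affine span of its image.

A set $S\subset U$ is *hyperplane absolute winning* (HAW) in $U$ if $S\cup(\mathbb R^d\setminus U)$ is HAW in the sense of [BFKRW]. Such sets are winning for Schmidt's game, have full dimension, and are closed under countable intersections.

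### Previous results

Badziahin and Velani [BV] conjectured that $\mathbf{Bad}(w)$ is winning on nondegenerate manifolds. Full dimension was proved by Beresnevich [Be] for analytic manifolds and by Yang [Y] for $C^n$ manifolds.

In the plane, An, Beresnevich and Velani [ABV] proved winning on $C^2$ nondegenerate curves, and on lines with $H(v)^{1-\varepsilon}|v|_L\gg1$ for some $\varepsilon>0$. For lines of rational direction, (D$_0$) suffices [An, ABV].

Beresnevich, Nesharim and Yang proved the HAW property in $\mathbb R^n$ [BNY1] and on analytic nondegenerate curves [BNY2]. Wu [Wu] extended [BNY1] to the full space of matrices.

The strongest results on manifolds are those of Datta and Shao [DS]. For graphs over the coordinates of largest weight, they prove the HAW property in two cases:

- $\phi$ is analytic and nondegenerate in $\mathbb R^n$;
- $\phi$ parametrises an affine subspace whose weighted exponent is less than $1$. This hypothesis implies $H(v)^{1-\varepsilon}|v|_L\gg1$ for some $\varepsilon>0$.

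This leaves out finitely smooth manifolds (recorded as open in [Z]), curved submanifolds of proper subspaces, and the critical exponent $1$. We treat all three.

### New results

For $C>0$ consider the following condition on forms:
$$H(v)|v|_L\gg(\log\log H(v))^C\quad\text{whenever $H(v)$ is large.}\tag{D$_C$}$$
It implies (D$_0$). Indeed, the multiples of a form with $|v|_L=0$ would violate it, and only finitely many forms of bounded height have $|v|_L\le1$.

**Theorem 1.** *Let $\phi:U\to L$ be nondegenerate in $L$.*

*(a) If (D$_C$) holds for every $C$, then $\phi^{-1}(\mathbf{Bad}(w))$ is HAW in $U$. In particular, this holds for every weight and every map that is nondegenerate in $\mathbb R^n$.*

*(b) There is $C_0=C_0(w,d,k)$ such that, if $\phi$ is $k$-nondegenerate and (D$_{C_0}$) holds, then $\phi^{-1}(\mathbf{Bad}(w))$ has Hausdorff dimension $d$ in every nonempty open subset of $U$.*

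Part (a) contains both main theorems of [DS]. The double logarithm cannot be removed.

**Theorem 2.** *Let $1\le d<n$ and let $w$ be any weight.*

*(a) For every $C>0$, some $d$-dimensional $L$ satisfies (D$_C$) although $L\cap\mathbf{Bad}(w)$ is not HAW in $L$.*

*(b) Some $d$-dimensional $L$ satisfies (D$_1$) although $L\cap\mathbf{Bad}(w)=\emptyset$.*

In particular, the theorem of [ABV] on lines is false with $\varepsilon=0$.

To treat arbitrary $L$, fix $0<\varepsilon<1$. Call a form *exceptional* if $|v|_L\le H(v)^{-1+\varepsilon}$. Let $X_\varepsilon$ be the set of $y\in L$ such that $H(v_j)|v_j(y)|\to0$ along some sequence of distinct exceptional forms. This set is disjoint from $\mathbf{Bad}(w)$, and it is the only obstruction to winning.

**Theorem 3.** *For every $L$ and every $\phi$ nondegenerate in $L$, the set $\phi^{-1}(\mathbf{Bad}(w)\cup X_\varepsilon)$ is HAW in $U$. Hence $\phi^{-1}(\mathbf{Bad}(w))$ is HAW if and only if $U\setminus\phi^{-1}(X_\varepsilon)$ is HAW.*

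For example, suppose the direction of $L$ is rational. Forms that are nonconstant on $L$ then have $|v|_L\gg1$, so only finitely many of them are exceptional, and (D$_0$) gives $X_\varepsilon=\emptyset$. Thus $\phi^{-1}(\mathbf{Bad}(w))$ is HAW if (D$_0$) holds, and is empty otherwise.

Finally, we obtain the inhomogeneous extension anticipated in [DS].

**Theorem 4.** *Let $\phi$ be nondegenerate in $L$, and suppose $\phi^{-1}(\mathbf{Bad}(w))$ is HAW in $U$. Then for every locally Lipschitz $\theta:U\to\mathbb R^n$, so is*
$$I_\theta=\Big\{x\in U:\ \liminf_{h\in\mathbb Z,\ |h|\to\infty}\ \max_i|h|^{w_i}\operatorname{dist}\big(h\phi_i(x)-\theta_i(x),\mathbb Z\big)>0\Big\}.$$

### Method

The reduction to fractal measures, and an induction over two parameters, come from [BNY1]. Lemma 8 develops the idea, used in [DS, Proposition 3.1], of running time backwards until two components of a wedge product balance. Using a derivative as an extra coordinate goes back to [BKM]. We freeze that derivative on each ball, so only affine functions of $\phi$ occur and analyticity is not needed. At the critical exponent we separate off the vectors that are short on all of $L$, and show that they occur at very few times.

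## 2. Tools

A nonzero measure $\mu$ on $\mathbb R^d$ with support $K$ is *Ahlfors regular and absolutely decaying* if there are $\alpha,\alpha'>0$ with the following properties. Every sufficiently small ball $B$ of radius $r$ centred on $K$ has $\mu(B)\asymp r^\alpha$. The $\epsilon r$-neighbourhood of any hyperplane meets $B$ in measure $O(\epsilon^{\alpha'}\mu(B))$.

**Criterion** [BNY1, Proposition 11]. *A HAW subset of $\mathbb R^d$ meets the support of every such measure. Conversely, a Borel set that meets all these supports is HAW.*

Fix such a measure with $K\cap U\neq\emptyset$. To prove that a Borel set is HAW in $U$, it suffices to find a point of $K$ in it. We may therefore shrink $U$ and assume that $\phi$ is $k$-nondegenerate. Balls are closed and centred on $K$ unless stated otherwise, and $\|g\|_B$ is the supremum of $|g|$ over the whole Euclidean ball $B$.

Among the coordinates that are nonconstant on $L$, choose one of largest weight. Denote its index by $*$, and put
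$$\lambda=1+w_*,\qquad \omega=\min_iw_i .$$

The following is a version of the goodness estimates of [KM, KLW].

**Lemma 5.** *There are a small ball $B_0=B(x_0,r_0)$ with $3^{n+2}B_0\subset U$, a first-order partial derivative $\partial$, and $\gamma>0$ with these properties. First, $|\partial\phi_*|\gg1$ on $B_0$. Second, if $f$ is affine on $L$, $g=f\circ\phi$, and $B\subset3^{n+2}B_0$ has radius $r$, then*
$$\|g\|_B\gg r^k|f|_L,\qquad \mu\{x\in B:|g(x)|<\epsilon\|g\|_B\}\ll\epsilon^\gamma\mu(B).\tag{1}$$
*For Lebesgue measure, $\gamma$ depends only on $d$ and $k$.*

*Proof.* At each point, some derivative of $\phi_*$ of order $j\in[1,k]$ is nonzero. Choose $x_0\in K\cap U$ for which $j$ is least. If $j\ge2$, a derivative of order $j-1$ vanishes on $K\cap U$ and has nonzero gradient at $x_0$. Then $K\cap B(x_0,r)$ lies within $o(r)$ of a hyperplane, contrary to absolute decay. So $j=1$.

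Next we prove the measure bound in (1) for polynomials $P$ of degree at most $k$, with some exponent $\gamma_0$, by induction on the degree. Rescale so that $B$ is a unit ball and $\|P\|_B=1$. If $|\nabla P|\le1/4$ on $B$, then $|P|\ge1/2$ there. Otherwise the induction hypothesis bounds the relative measure of $\{|\nabla P|<\epsilon^{1/3}\}$ by a constant times a power of $\epsilon$. Cover the rest of $K\cap B\cap\{|P|<\epsilon\}$ by balls of radius $\epsilon^{1/2}$ centred at a maximal $\epsilon^{1/2}$-separated subset. Their total measure is $O(\mu(B))$. In each of them, Taylor's formula puts $\{|P|<\epsilon\}$ within $O(\epsilon^{2/3})$ of a hyperplane. Absolute decay completes the induction.

Now fix a small $\rho\in(0,1/2)$. Choose $a=a(\rho,d,k)\in(0,\rho)$ so that $\|P\|_{B'}\ge4a\|P\|_B$ for all such $P$, whenever $B'$ has radius $\rho r$ and centre in $B$. By nondegeneracy and continuity of the $k$-th derivatives, there is a small ball $\Omega$ about $x_0$ with the following property. If $2B\subset\Omega$, the degree $k$ Taylor polynomial $P$ of $g$ at the centre of $B$ satisfies
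$$\|P\|_B\gg r^k|f|_L,\qquad\|g-P\|_{2B}\le a\|P\|_B .$$
This gives the first bound in (1). It also gives $\|g\|_{B'}\ge a\|g\|_B$.

We show by induction on $j\ge0$, for all such $B$, that $E=\{x\in B\cap K:|g(x)|<a^j\|g\|_B\}$ has measure at most $2^{-j}\mu(B)$. For $j\ge1$, cover $E$ by balls $D_i$ of radius $\rho r$ centred at a maximal $\rho r$-separated subset of $E$. On these balls $|P|\ll\rho\|P\|_B$. The polynomial case gives $\sum\mu(D_i)\ll\rho^{\gamma_0}\mu(B)$. This sum is at most $\mu(B)/2$ if $\rho$ is small in terms of $d$, $k$ and $\mu$. On $E\cap D_i$ we have $|g|<a^{j-1}\|g\|_{D_i}$, and $2D_i\subset2B$. So the induction hypothesis applies.

Take $\gamma=\log2/\log(1/a)$ and $r_0$ small. ∎

From now on, implied constants may depend on $\phi,L,w,\mu,B_0$ and on the fixed exponents in our statements. They never depend on the times, scales, vectors or sub-balls being considered.

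For $t\ge0$ and $v=(p,q)\in\mathbb R^{n+1}$, put
$$g_{t,x}v=\big(e^tv(\phi(x)),e^{-w_1t}q_1,\dots,e^{-w_nt}q_n\big),\qquad\|v\|_{t,x}=|g_{t,x}v|,$$
where $|\cdot|$ is the Euclidean norm. Note that $\det g_{t,x}=1$. For a rational subspace $V$, let $\operatorname{cov}_{t,x}(V)$ be the covolume of $V\cap\mathbb Z^{n+1}$ in this norm. The zero subspace has covolume $1$.

We need a relative form of quantitative nondivergence; compare [Sa].

**Lemma 6.** *Let $B\subset B_0$ be a ball, $P$ a rational subspace, $\xi$ a linear functional, $t\ge0$ and $\rho>0$. Put*
$$|v|_x=\rho\big(\|v\|_{t,x}^2+\xi(v)^2\big)^{1/2}.$$
*There is a rational subspace $W\subset P$ whose $|\cdot|_x$-covolume is $O(1)$ for all $x\in B$, and such that for all $\epsilon>0$,*
$$\mu\{x\in B:|v|_x<\epsilon\text{ for some integer }v\in P\setminus W\}\ll\epsilon^\gamma\mu(B).$$
*The constants are independent of $B,P,\xi,t,\rho$.*

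*Proof.* We use the Kleinbock–Margulis marking theorem in the form [K, Theorem 2.1]. Let $D$ be an open ball centred on $K$, with $\mu$ doubling on $3^{n+1}D$. Let $\psi_V\ge0$ be continuous functions on $3^{n+1}D$, indexed by a poset whose chains have at most $n+1$ elements. Suppose that:

- they satisfy the measure bound of (1), uniformly, on balls in $3^{n+1}D$;
- $\sup_{D\cap K}\psi_V\ge1$ for every $V$;
- at each point only finitely many of them are less than $1$.

The theorem says that, outside a set of measure $O(\epsilon^\gamma\mu(D))$, each $x\in D$ has a chain $\Sigma$ such that $\epsilon\le\psi_V(x)\le1$ for $V\in\Sigma$, and $\psi_V(x)\ge1$ for every other $V$ comparable with all members of $\Sigma$.

Let $c_V(x)$ be the $|\cdot|_x$-covolume of $V$. Only one row of the map $v\mapsto(g_{t,x}v,\xi(v))$ depends on $x$. So $c_V$ is the length of a vector whose boundedly many coordinates are affine functions of $\phi(x)$. Using the coordinate with largest supremum, we see that $c_V$ satisfies the measure bound in (1). In particular, $\|c_V\|_B\ll\sup_{B\cap K}c_V$.

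Choose $W\subset P$ minimising $\sup_{B\cap K}c_W$. The minimum is at most $1$, because $W=0$ is allowed. Put $\psi_V=c_V/\sup_{B\cap K}c_W$. Apply the marking theorem on the interior of $2B$ to the rational $V$ with $W\subsetneq V\subset P$. We may assume $\epsilon\le1$.

Suppose $x\in B\cap K$ has a chain $\Sigma$, and $v\in P\setminus W$ is an integer vector. Let $V$ be the largest member of $\Sigma\cup\{W\}$ not containing $v$. Then $V'=V+\mathbb Rv$ is comparable with all members of $\Sigma$. Hence $\epsilon\le\psi_{V'}(x)\le\psi_V(x)|v|_x\le|v|_x$. ∎

Our last tool is a measure version of the Cantor potential game used in [BNY1]. Fix an integer $m\ge1$. A ball has *level* $s\in m\mathbb Z_{\ge0}$ if it lies in $B_0$ and has radius $r_0e^{-s}$.

A *rule* assigns to each ball $B$ of each level $s$ countably many *obstacles* $(E,\sigma)$. Here $E\subset B$ is Borel, $\sigma\in m\mathbb Z$ and $\sigma\ge s$. The *$\kappa$-weight* of the rule is
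$$\sup_B\sum_{(E,\sigma)}e^{\kappa(\sigma-s)}\frac{\mu(E)}{\mu(B)}.$$
A chain $B_0\supset B_m\supset B_{2m}\supset\cdots$, indexed by level, is *successful* if $B_\sigma\not\subset E$ for every obstacle $(E,\sigma)$ assigned to one of its balls. The limit point of a successful chain is an *outcome*. Outcomes lie in $K$.

**Lemma 7.** *Given $\kappa>0$, let $m$ be large enough. Then every rule of $\kappa$-weight at most $1/4$ has outcomes, and they form a set of dimension at least $\alpha-O(1/m)$.*

*Proof.* By Ahlfors regularity, each ball of level $s$ contains $2J$ balls of level $s+m$ with disjoint doubles, where $J\asymp e^{\alpha m}$ is a fixed integer. Call them its children. For a finite chain ending in a ball $B$ of level $s$, put
$$\Phi=\sum e^{\kappa(\sigma-s)}\frac{\mu(E\cap B)}{\mu(B)},$$
summed over all obstacles assigned to balls of the chain. Initially $\Phi\le1/4$.

Suppose $\Phi\le1/2$. The contributions of the existing obstacles to the children add up to $O(e^{(\alpha-\kappa)m})$. For large $m$, at least $J$ children therefore receive at most $1/4$. After adding their own obstacles, these children have $\Phi\le1/2$.

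Keep $J$ such children at every step. Each resulting chain is successful, since $\mu(E\cap B_\sigma)\le\mu(B_\sigma)/2$ for each of its obstacles. By the mass distribution principle, the limit set has dimension at least $(\log J)/m$. ∎

## 3. Subspaces of small covolume

Assume (D$_0$) throughout Sections 3–5. For a ball $B\subset B_0$ define
$$N_{t,B}(v)=\sup_{x\in B}\|v\|_{t,x},\qquad N_t=N_{t,B_0},$$
$$P_t(R)=\operatorname{span}\{v\in\mathbb Z^{n+1}:N_t(v)\le e^R\}.$$
For $x,x'\in B_0$ we have
$$\|v\|_{t',x}\le e^{|t-t'|}\|v\|_{t,x},\qquad\|v\|_{t,x'}\ll(1+e^{\lambda t}|x-x'|)\|v\|_{t,x}.\tag{2}$$
The second bound holds because $\phi_i$ is constant when $w_i>w_*$. By (1), for $B$ of level $s$,
$$N_t(v)\asymp\max\Big(e^t|v|_L,\ \max_ie^{-w_it}|q_i|\Big),\qquad N_{t,B}(v)\gg e^{-ks}N_t(v).\tag{3}$$
Every nonzero integer vector satisfies
$$\|v\|_{t,x}\ge e^{-t},\qquad N_t(v)\gg1.\tag{4}$$
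The last bound is clear if $q=0$ or $H(v)\ge e^t$, and follows from (D$_0$) otherwise.

We also have
$$P_t(R)=\mathbb R^{n+1}\ \Longrightarrow\ (n+1)R\ge\lambda t-O(1).\tag{5}$$
To see this, use the invertible linear map $v\mapsto\big(v(\phi(x_0)),\,q\cdot\partial\phi(x_0),\,(q_i)_{i\ne*}\big)$. If $N_t(v)\le e^R$, its first two coordinates are $O(e^{R-t})$, and $|q_i|\le e^{R+w_it}$. Taking the determinant of $n+1$ independent integer vectors gives (5).

Let $V$ be rational with $1\le\dim V\le n$. Apply $g_{t,x}$ to the wedge product of a basis of $V\cap\mathbb Z^{n+1}$. Split the result into the terms that contain the first basis vector of $\mathbb R^{n+1}$ and those that do not. Let $F^+(t)$ be the supremum over $x\in B$ of the norm of the first part. Let $F^-(t)$ be the norm of the second part, which does not depend on $x$. Then
$$\sup_{x\in B}\operatorname{cov}_{t,x}(V)^2=F^+(t)^2+F^-(t)^2.$$
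A sum of at most $n-1$ weights is at most $1-\omega$, and a nonempty sum is at least $\omega$. Hence for $T\le t$,
$$F^+(T)\le e^{-\omega(t-T)}F^+(t),\qquad F^-(t)\le e^{-\omega(t-T)}F^-(T).\tag{6}$$

Put $\zeta=\omega/(2n+2)$.

**Lemma 8.** *There are $C_1=C_1(w)\ge1$ and $R_0\ge1$ with the following property. Let $B\subset B_0$, $t\ge0$, $R\ge R_0$, and let $V$ be rational with $1\le\dim V\le n$. Suppose that*

*(a) $N_{T,B}(v)\ge e^{-R}$ for all nonzero integer $v$ and all $T\in[\zeta t,t]$;*

*(b) $\operatorname{cov}_{t,x}(V)\le e^R$ for all $x\in B$.*

*Then, for all $x\in B$:*

*(i) $N_{t,B}(v)\le e^{C_1R}\|v\|_{t,x}$ for all $v\in V$;*

*(ii) $\operatorname{cov}_{t,x}(V)\ge e^{-C_1R}$;*

*(iii) $V$ is spanned by integer vectors with $N_{t,B}(v)\le e^{C_1R}$.*

*For $B=B_0$, hypothesis (a) is automatic.*

*Proof.* The last sentence follows from (4) if $R_0$ is large. Let $T$ be the largest number in $[0,t]$ with $F^+(T)\le F^-(T)$, and let $T=0$ if there is none. We claim that
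$$N_{T,B}(v)\ll\|v\|_{T,x}\qquad(v\in V,\ x\in B).\tag{7}$$
For $T=0$ this follows from (2). Otherwise $F^-(T)>0$, so $(\sum e^{-2w_iT}q_i^2)^{1/2}$ is a Euclidean norm on $V$ that does not depend on $x$. Compute the wedge product in an orthonormal basis for this norm. This shows that the functional $v\mapsto e^Tv(\phi(x))$ on $V$ has norm at most $F^+(T)/F^-(T)\le1$, which proves (7).

Suppose $T<t$. By continuity $F^-(T)\le F^+(T)$, so (6) gives $\operatorname{cov}_{T,x}(V)\ll e^{R-\omega(t-T)}$. Minkowski's theorem and (7) give a nonzero integer $v\in V$ with
$$N_{T,B}(v)^{\dim V}\ll e^{R-\omega(t-T)}.$$
If $T\ge\zeta t$, then (a) gives $\omega(t-T)\le(n+1)R+O(1)$. If $T<\zeta t$, the first bound in (4) gives $\omega t\le R+(n+1)T+O(1)$, and hence $\omega t\le2R+O(1)$. So in all cases $t-T\le(n+2)R/\omega$, provided $R_0$ is large.

Now (2) and (7) give (i), with a constant depending only on $w$. By (i) and (a), all successive minima of $V\cap\mathbb Z^{n+1}$ for $\|\cdot\|_{t,x}$ are at least $e^{-C'R}$, where $C'=C'(w)$. Their product is comparable to $\operatorname{cov}_{t,x}(V)\le e^R$. This gives (ii), and it bounds every minimum by $e^{C''(w)R}$. Applying (i) again and enlarging $C_1$ gives (iii). ∎

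## 4. Vectors that are not short on all of $L$

Put $A=k+1\ge3$ and $\eta=1/(4n+4)$.

**Lemma 9.** *Let $l$ be large enough. Let $s$ and $\sigma=\lambda t-l$ be levels with $l\le s\le\sigma$. Let $B$ have level $s$, and let $P$ be a rational subspace. Suppose that*

*(R1) $N_{T,B}(v)\ge e^{-Al}$ for all nonzero integer $v$ and all $T\in[\zeta t,t]$;*

*(R2) $N_{t,B}(v)>e^{C_1Al}$ for all integer $v\notin P$.*

*Then there is a Borel set $E\subset B$ with $\mu(E)\ll e^{-\gamma\eta l}\mu(B)$ and the following property. If $B'\subset B$ has level $\sigma$ and $B'\not\subset E$, then $N_{t,B'}(v)\ge e^{\eta l}$ for all integer $v\notin P$.*

*Proof.* Let $z$ be the centre of $B$, and put
$$\xi(v)=e^{t-\sigma}\,q\cdot\partial\phi(z),\qquad|v|_x=e^{-2\eta l}\big(\|v\|_{t,x}^2+\xi(v)^2\big)^{1/2}.$$
Let $B'\subset B$ have level $\sigma$. For each $v$, the mean value theorem gives a point $z'\in B'$ with $e^{t-\sigma}|q\cdot\partial\phi(z')|\ll N_{t,B'}(v)$. Since $\phi$ is $C^2$, and $\phi_i$ is constant when $w_i>w_*$,
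$$e^{t-\sigma}|q\cdot(\partial\phi(z')-\partial\phi(z))|\ll e^{\lambda t-\sigma-s}N_{t,B'}(v)\le N_{t,B'}(v).$$
So there is a constant $C_2$ with
$$|v|_x\le C_2e^{-2\eta l}N_{t,B'}(v)\qquad(x\in B').\tag{8}$$

Apply Lemma 6 to these norms and the whole space $\mathbb R^{n+1}$. It gives a subspace $W$. The norm of $\xi$ with respect to $\|\cdot\|_{t,x}$ is at least $e^{\lambda t-\sigma}|\partial\phi_*(z)|\gg e^l$. Thus $\mathbb Z^{n+1}$ has $|\cdot|_x$-covolume $\gg e^{l-2\eta(n+1)l}=e^{l/2}$. For large $l$ it follows that $W\ne\mathbb R^{n+1}$.

Also $\operatorname{cov}_{t,x}(W)\ll e^{2\eta nl}$ on $B$. If $W\neq0$, then (R1) lets us apply Lemma 8(iii) with $R=Al$, and (R2) gives $W\subset P$. This inclusion is trivial if $W=0$.

Let $E$ be the set of $x\in B$ such that $|v|_x<C_2e^{-\eta l}$ for some integer $v\notin P$. Lemma 6 bounds its measure. Applying (8) at a point of $B'\setminus E$ finishes the proof. ∎

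**Proposition 10.** *Let $0<\delta<1$. There is $\kappa>0$ such that, for all $m\ge1$, $b>0$ and $t_1\ge0$, some rule of $\kappa$-weight at most $1/8$ has the following property. If an outcome $x$ satisfies*
$$\|v\|_{t,x}\ge b\quad\text{for all }t\ge t_1\text{ and all nonzero integer }v\in P_t(\delta t),\tag{9}$$
*then $\phi(x)\in\mathbf{Bad}(w)$.*

*Proof.* Put $\nu=\delta/((C_1+1)A)<1/2$, and fix an integer $M>\max(C_1A/\eta,\,2/\zeta)$. Let $l_0$ be a large multiple of $m$. Call $(t,l)$ *admissible* if $\lambda t,l\in m\mathbb Z$ and $l_0\le l\le\nu t$. For an admissible pair put
$$\sigma=\lambda t-l,\qquad s=\begin{cases}l&\text{if }Ml>\nu t,\\ \lambda t-Ml&\text{if }Ml\le\nu t.\end{cases}$$
Then $l\le s\le\sigma$ and $\sigma-s\le2Ml/\nu$. For given $s$ and $l$ there are $O(l)$ possible values of $t$.

*The rule.* For each admissible pair, consider every ball of level $s$ that satisfies (R1) and (R2) with $P=P_t(\delta t)$. Assign to it the obstacle $(E,\sigma)$ from Lemma 9. With $\kappa=\gamma\eta\nu/(4M)$, the weight is
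$$O\Big(\sum_{l\ge l_0}le^{-\gamma\eta l/2}\Big),$$
which is at most $1/8$ for large $l_0$.

*The induction.* Let $(B_s)$ be a successful chain whose outcome $x$ satisfies (9). Let $t_0$ be the least time in an admissible pair. For large $l_0$ we have $t_1\le t_0\le2l_0/\nu$. We claim that for every admissible pair,
$$N_{t,B_{\lambda t-l}}(v)\ge e^{\eta l}\qquad\text{for all integer }v\notin P_t(\delta t).\tag{10}$$
Note first that (10) for $(t,l_0)$, together with (2) and (9), implies for large $l_0$ that
$$\|v\|_{t,x}\ge e^{-2l_0}\qquad\text{for all nonzero integer }v.\tag{11}$$
We prove (10) by upward induction on $t$ and, for fixed $t$, downward induction on $l$. Since the chain is successful, it suffices to check (R1) and (R2) for $B_s$.

Suppose $Ml>\nu t$, so that $s=l$. By (3) and (4), $N_{T,B_s}(v)\gg e^{-kl}$ for all $T\ge0$ and all nonzero integer $v$. This gives (R1). For integer $v\notin P_t(\delta t)$,
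$$N_{t,B_s}(v)\gg e^{\delta t-kl}\ge e^{(C_1A+1)l},$$
which gives (R2).

Suppose $Ml\le\nu t$. Then $(t,Ml)$ is admissible, and (10) for that pair gives (R2), since $\eta M>C_1A$. Moreover $\zeta t\ge\zeta Ml_0/\nu\ge t_0$. So each $T\in[\zeta t,t]$ is within $m$ of an admissible time $t'<t$. By (11) at $t'$ and (2),
$$\|v\|_{T,x}\ge e^{-2l_0-m}\ge e^{-Al}$$
for all nonzero integer $v$. Since $x\in B_s$, this gives (R1). The claim follows.

*Conclusion.* By (11) and (2), $\|v\|_{T,x}\ge e^{-3l_0}$ for all $T\ge t_0$ and all forms $v$. Take $T=\log H(v)+T_0$, where $T_0\ge t_0$ is a large constant. The last $n$ coordinates of $g_{T,x}v$ then have norm at most $e^{-3l_0}/2$. Hence $e^{T_0}H(v)|v(\phi(x))|\ge e^{-3l_0}/2$. ∎

## 5. Vectors that are short on all of $L$

For an integer $R\ge1$, let $S_R=\{t\in\mathbb Z_{\ge0}:P_t(R)\ne0\}$.

**Lemma 11.** *For $T\ge2$ we have $\#(S_R\cap[0,T])\ll R(\log T)^{n+1}$. If (D$_C$) holds, then*
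$$\#S_R\ll R\exp\big((n+1)(1+1/\omega)R/C\big).$$

*Proof.* We first prove the following. If $\rho\ge1$ and $V\ne0$ is spanned by integer vectors with $N_t\le e^\rho$, and also by integer vectors with $N_{t'}\le e^\rho$, then
$$|t-t'|\ll\rho.\tag{12}$$
For $V=\mathbb R^{n+1}$ this follows from (5). Otherwise, take $B=B_0$ in (6). At the midpoint of $t$ and $t'$, both $F^+$ and $F^-$ are at most $e^{n\rho-\omega|t-t'|/2}$. On the other hand, Lemma 8(ii) with $R=R_0$ shows that the supremum over $B_0$ of the covolume of $V$ is $\gg1$ at every time. This proves (12).

Consider the binary tree of intervals $[i2^hR,(i+1)2^hR)$, $h\ge0$, inside the shortest such interval containing $[0,T]$. It has $O(\log T)$ generations, and its leaves have length $R$. Put
$$V(I)=\sum_{t\in I\cap\mathbb Z}P_t(R).$$
By (2), for every $t\in I$ the space $V(I)$ is spanned by integer vectors with $N_t\le e^{2|I|}$. By (12), a given nonzero subspace equals $V(I)$ for $O(1)$ intervals in each generation, and so for $O(\log T)$ intervals in all.

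Let $u_j$ be the largest number of leaves meeting $S_R$ inside an interval $I$ with $\dim V(I)\le j$, taken to be $0$ if there is no such interval. Then $u_0=0$. Suppose $V(I)\neq0$. A leaf in $I$ is either one of the $O(\log T)$ intervals $I'\subset I$ with $V(I')=V(I)$, or it lies in a child of one of them whose space is strictly smaller. Hence $u_j\ll(1+u_{j-1})\log T$. This gives $u_{n+1}\ll(\log T)^{n+1}$, which is the first claim.

Now assume (D$_C$). Let $t\in S_R$ be large with $t\ge2R$, and take a nonzero integer $v$ with $N_t(v)\le e^R$. Then $v$ is a form, $H(v)\le e^{t+R/\omega}$, and $|v|_L\ll e^{R-t}$. By (D$_0$), $H(v)\gg e^{t/2}$. So (D$_C$) gives
$$(\log t)^C\ll H(v)|v|_L\ll e^{(1+1/\omega)R}.$$
Thus $S_R\subset[0,T]$ for some $T$ with $\log T\ll e^{(1+1/\omega)R/C}$. The second claim follows from the first. ∎

Put
$$c=\frac1{2nC_1},\qquad C_0=\frac{4(n+1)(1+1/\omega)}{\gamma c}.$$

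**Proposition 12.** *Assume (D$_{C_0}$). There is $\kappa>0$ such that, for every $m\ge1$, there are $t_1$ and a rule of $\kappa$-weight at most $1/8$ all of whose outcomes satisfy (9) with $\delta=1/(2n+2)$ and $b=1/e$.*

*Proof.* Let $R_1$ be a large integer. Consider the pairs of integers $(t,R)$ with
$$R\ge R_1,\qquad t\in S_R,\qquad t\ge(n+1)R.$$
By (5) and $\lambda>1$, the space $P_t(R)$ is proper. Put
$$E_{t,R}=\{x\in B_0:\|v\|_{t,x}<2\text{ for some integer }v\in P_t(R)\setminus P_t(R-1)\}.$$

Apply Lemma 6 to $B_0$, the space $P_t(R)$ and the norms $e^{-cR}\|\cdot\|_{t,x}$. The resulting subspace satisfies $\operatorname{cov}_{t,x}(W)\ll e^{R/(2C_1)}$ on $B_0$. Lemma 8(iii), with $2R/(3C_1)$ in place of $R$, gives $W\subset P_t(2R/3)\subset P_t(R-1)$. Therefore
$$\mu(E_{t,R})\ll e^{-\gamma cR}.$$

Let $\sigma_R$ be the least multiple of $m$ that is at least $(nC_1+1)R$. Assign all the obstacles $(E_{t,R},\sigma_R)$ to $B_0$, and none to other balls. Put $\kappa=\gamma c/(2nC_1+2)$. Lemma 11 gives $\#S_R\ll Re^{\gamma cR/4}$, so the weight is
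$$O\Big(e^{\kappa m}\sum_{R\ge R_1}Re^{-\gamma cR/4}\Big).$$
This is at most $1/8$ for large $R_1$.

Let $x$ be the outcome of a successful chain. For a pair $(t,R)$ as above, choose $x'\in B_{\sigma_R}\setminus E_{t,R}$. The covolume of $P_t(R)$ is at most $e^{nR}$ throughout $B_0$. So for $v\in P_t(R)$, (3) and Lemma 8(i) give
$$e^t|v(\phi(x))-v(\phi(x'))|\ll e^{t-\sigma_R}|v|_L\ll e^{-\sigma_R}N_t(v)\le e^{-R}\|v\|_{t,x}.$$
Hence $\|v\|_{t,x'}\le2\|v\|_{t,x}$. It follows that $\|v\|_{t,x}\ge1$ for all integer $v\in P_t(R)\setminus P_t(R-1)$.

The set $S_{R_1-1}$ is finite, so $P_t(R_1-1)=0$ for all large integers $t$. For these $t$ we get $\|v\|_{t,x}\ge1$ for every nonzero integer $v\in P_t(\lfloor t/(n+1)\rfloor)$. For large real $t$ and $t'=\lceil t\rceil$, (2) gives $P_t(\delta t)\subset P_{t'}(\lfloor t'/(n+1)\rfloor)$. Applying (2) once more gives (9), with $t_1$ independent of the chain. ∎

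## 6. Proofs of Theorems 1, 3 and 4

**Proof of Theorem 1.** Assume (D$_{C_0}$), and put $\delta=1/(2n+2)$. Let $\kappa$ be the smaller of the constants in Propositions 10 and 12, and let $m$ be large. Take the rule and the number $t_1$ from Proposition 12. Then take the rule from Proposition 10 for this $t_1$ and $b=1/e$.

The union of the two rules has $\kappa$-weight at most $1/4$, and all its outcomes lie in $\phi^{-1}(\mathbf{Bad}(w))$. Letting $m\to\infty$ in Lemma 7 gives
$$\dim\big(K\cap B_0\cap\phi^{-1}(\mathbf{Bad}(w))\big)\ge\alpha.$$
In case (a) this applies to every $\mu$, so the Criterion gives the HAW property. When $L=\mathbb R^n$ we have $|v|_L\gg1$, so every (D$_C$) holds.

For (b), take Lebesgue measure and replace $U$ by any nonempty open subset. Then $\alpha=d$, and $C_0$ depends only on $w,d,k$. ∎

**Proof of Theorem 3.** If (D$_0$) fails, there are distinct forms with $H(v_j)|v_j|_L\to0$. (If some form vanishes on $L$, take its multiples.) Then $X_\varepsilon=L$ and there is nothing to prove. So assume (D$_0$).

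For $0<b\le1$, let $Y_b$ be the set of $x\in U$ with $H(v)|v(\phi(x))|\ge b$ for all exceptional forms $v$. Put $\delta=\varepsilon/(2(n+1)C_1)$. We show that all $x\in Y_b\cap B_0$ satisfy (9), with a common $t_1$.

For large $t$, the space $P_t(\delta t)$ is proper by (5), and its covolume on $B_0$ is at most $e^{n\delta t}$. Suppose it contains a nonzero integer $v$ with $\|v\|_{t,x}<1$. Then $v$ is a form with $H(v)\le e^t$. Lemma 8(i) and (3) give $|v|_L\ll e^{-t+\varepsilon t/2}$. So $v$ is exceptional if $t$ is large, and
$$\|v\|_{t,x}\ge H(v)|v(\phi(x))|\ge b.$$
This proves (9).

By Proposition 10, Lemma 7 and the Criterion, $\phi^{-1}(\mathbf{Bad}(w))\cup(U\setminus Y_b)$ is HAW. The set
$$Z=\{x\in U:v(\phi(x))\ne0\text{ for all forms }v\}$$
is also HAW, since by (1) and (D$_0$) it has full $\mu$-measure in $B_0$.

Intersect $Z$ with the preceding sets for $b=1,\frac12,\frac13,\dots$. Every point of $Z\setminus\phi^{-1}(X_\varepsilon)$ lies in some $Y_{1/j}$. So the intersection, which is HAW, lies in $\phi^{-1}(\mathbf{Bad}(w)\cup X_\varepsilon)$. The second assertion follows because $X_\varepsilon$ and $\mathbf{Bad}(w)$ are disjoint. ∎

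**Proof of Theorem 4.** We use the separation argument of [ABV]. For $b>0$, let $G_b$ be the set of $x\in U$ with $\max_i|h|^{w_i}\operatorname{dist}(h\phi_i(x),\mathbb Z)\ge b$ for all integers $h\ne0$. Since $\phi^{-1}(\mathbf{Bad}(w))=\bigcup_jG_{1/j}$, it suffices to show that each $I_\theta\cup(U\setminus G_b)$ meets $K$.

By absolute decay there is $\beta\in(0,1/2)$ such that every ball in $B_0$ of radius $r$ contains a ball of radius $\beta r$ missing the $\beta r$-neighbourhood of any prescribed hyperplane. We construct nested balls $D_j$ of radii $r_j=\beta^jr_0$, starting from $D_0=B_0$.

Fix a small $a>0$ and put $Q_j=(a/r_j)^{1/\lambda}$. For large $j$, call $(h,p)\in\mathbb Z\times\mathbb Z^n$ *dangerous* at $x\in D_j\cap G_b$ if
$$Q_{j-1}<|h|\le Q_j,\qquad|h\phi_i(x)-p_i-\theta_i(x)|\le a^2Q_j^{-w_i}\quad(1\le i\le n).$$

The function $h\phi_i-\theta_i$ varies by $O(aQ_j^{-w_i})$ on $D_j$, because $\phi_i$ is constant when $w_i>w_*$. So if $(h,p)$ is dangerous at $x$ and $(h',p')$ is dangerous at $x'$, then
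$$|(h-h')\phi_i(x)-(p_i-p_i')|\ll aQ_j^{-w_i}\qquad(1\le i\le n).$$
For small $a$, the condition $x\in G_b$ forces $h=h'$, and then $p=p'$. Consequently
$$|\phi_*(x)-\phi_*(x')|\ll\frac{a^2Q_j^{-w_*}+r_j}{Q_{j-1}}\le\big(a/\beta+o(1)\big)r_j .$$

Since $\phi_*$ is $C^2$ and $|\nabla\phi_*|\gg1$, for small $a$ and large $j$ all points with a dangerous pair lie within $\beta r_j$ of one hyperplane. Choose $D_{j+1}$ to avoid them. The limit point lies in $K$. If it lies in $G_b$, then the lower limit defining $I_\theta$ is at least $a^2\beta$. ∎

## 7. Proof of Theorem 2

Order the weights so that $w_n$ is smallest, and put $\tau=1/w_n\ge2$. In this section $|\cdot|$ is the maximum norm. Fix $C>0$ and a real sequence with $|z_j|\le j$. We construct $L$ satisfying (D$_C$), parametrised by $x\in\mathbb R^d$, such that
$$\liminf_{j\to\infty}j^C|x_1-z_j|=0\ \Longrightarrow\ \text{the point with parameter $x$ is not in }\mathbf{Bad}(w).\tag{13}$$

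**The last coordinate.** Choose primes $h_j$ with $h_j^{\tau+5/4}\le h_{j+1}\le2h_j^{\tau+5/4}$. Put $f_j=(-z_j,1,0,\dots,0)\in\mathbb R^{d+1}$. Choose $u_j\in\mathbb Z^{d+1}$ successively so that
$$\Big|\frac{u_{j+1}}{h_{j+1}}-\frac{u_j}{h_j}-j^Ch_j^{-\tau-1}f_j\Big|\le\frac1{h_{j+1}}.$$
Then $u_j/h_j$ converges to a vector $a$. Summing the tail gives
$$h_ja-u_j=h_j^{-\tau}\big(j^Cf_j+O(h_j^{-1/4})\big).\tag{14}$$
For large $j$, the prime $h_j$ does not divide $u_j$. Otherwise a subsequence of integer vectors $u_j/h_j$ would converge to $a$, and so would eventually equal $a$, contrary to (14).

We claim that for all large integers $h$ and all $u\in\mathbb Z^{d+1}$,
$$|ha-u|\gg h^{-\tau}(\log\log h)^C.\tag{15}$$
Choose $j$ with $h_{j-1}^{\tau-1/8}<h\le h_j^{\tau-1/8}$. Then $\log\log h\ll j$. If $u/h=u_j/h_j$, then $h$ is a multiple of $h_j$, and (14) gives (15). Otherwise
$$|ha-u|\ge\frac1{h_j}-h\Big|a-\frac{u_j}{h_j}\Big|\ge\frac1{h_j}-O\big(j^{C+1}h_j^{-9/8}\big)\ge\frac1{2h_j}.$$
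Also $h_j\le2h^{(\tau+5/4)/(\tau-1/8)}\le2h^{26/15}$. Since $26/15<\tau$, (15) follows.

**The subspace.** Write $\tilde x=(1,x)$ and put
$$L=\{(x,\ a_{d+1}\cdot\tilde x,\ \dots,\ a_n\cdot\tilde x):x\in\mathbb R^d\}.$$
Here $a_n=a$, and $a_{d+1},\dots,a_{n-1}$, if there are any, are independent and uniformly distributed in $[0,1]^{d+1}$. We may take
$$|v|_L=\Big|(p,q_1,\dots,q_d)+\sum_{i>d}q_ia_i\Big|.$$

Fix $q$ with $(q_{d+1},\dots,q_{n-1})\ne0$. The sum above is uniformly distributed modulo $\mathbb Z^{d+1}$. So the probability that $|v|_L\le H(v)^{-3/4}$ for some $p$ is $O(H(v)^{-3/2})$. There are $O(Q)$ vectors $q$ of height at most $Q$, so these probabilities are summable. By the Borel–Cantelli lemma, we can fix the $a_i$ so that all such forms of large height have $|v|_L>H(v)^{-3/4}$.

Any other form with $|v|_L<1$ has $q_n\ne0$, and $|q_i|\ll|q_n|$ for all $i$. Hence $H(v)\asymp|q_n|^\tau$, and (15) applies. This proves (D$_C$).

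Let $v_j$ have $(p,q_1,\dots,q_d)=-u_j$ and $q_n=h_j$, with all other entries zero. Then $H(v_j)\asymp h_j^\tau$. By (14), the point $y\in L$ with parameter $x$ satisfies
$$H(v_j)|v_j(y)|\ll j^C|x_1-z_j|+o(1).$$
This proves (13).

**Part (a).** Fix an integer $b>\max(2,2^C)$, and let
$$F=\Big\{\sum_{i\ge1}e_ib^{-i}:e_i\in\{0,1\}\Big\}.$$
As $j$ runs through $[2^i,2^{i+1})$, let $z_j$ run through the $2^i$ partial sums of length $i$. For $x_1\in F$, one of these $j$ satisfies
$$j^C|x_1-z_j|\le2^C(2^C/b)^i,$$
and the right side tends to $0$. By (13), no parameter in $F^d$ gives a badly approximable point. But $F^d$ is a self-similar set that satisfies the open set condition and lies in no hyperplane, so its natural measure is Ahlfors regular and absolutely decaying [KLW]. By the Criterion, $L\cap\mathbf{Bad}(w)$ is not HAW.

**Part (b).** Take $C=1$. Since $\sum1/(j\log(j+2))$ diverges, we can choose $z_1=0$ and $|z_{j+1}-z_j|\le1/(j\log(j+2))$ so that $\limsup z_j=+\infty$ and $\liminf z_j=-\infty$. Every real $x_1$ lies between $z_j$ and $z_{j+1}$ for infinitely many $j$. Hence $\liminf j|x_1-z_j|=0$, and (13) gives $L\cap\mathbf{Bad}(w)=\emptyset$. ∎
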